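\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\sS}{{\mathbf S}}
\newcommand{\sX}{{\mathbf X}}
\newcommand{\sG}{{\mathbf G}}
\newcommand{\hpi}{\widehat{\pi}_1}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Infinitely many aspherical 4-manifolds with the same finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many closed aspherical 4-manifolds whose fundamental groups are residually finite, are pairwise non-isomorphic, and have the same finite quotients. So the finiteness theorem known in dimension three fails in every higher dimension. The manifolds are surface bundles over surfaces. For such bundles with dense monodromy and fiber genus at least four, the finite quotients record exactly the two genera and the absolute value of the signature. We also classify Heegaard splittings and trisections by their finite quotients: these record exactly the genus and the profinite homotopy type of the manifold. In particular the finite quotients of a group trisection never detect an exotic smooth structure.
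\end{abstract}
\maketitle

\section{Introduction}
Two finitely generated groups have the same set of finite quotients exactly when their profinite completions are isomorphic \cite{DFPR}. One can hope to recover a group from this information only if it is residually finite, and to recover a closed manifold up to homotopy from its group only if the manifold is, say, aspherical. We write $\hpi(X)$ for the profinite completion of $\pi_1(X)$.

In dimension three this hope is very nearly realized. Hempel \cite{Hem} showed that the mapping tori of a periodic surface homeomorphism and of its powers prime to the period have the same finite quotients, although they are often distinct. Wilkes \cite{Wil} showed that there are no other such pairs of closed orientable Seifert fibered spaces. Liu \cite{Liu}, for hyperbolic manifolds, and Xu \cite{Xu1}, in general, proved that only finitely many closed orientable 3-manifolds can share their finite quotients. Recently Xu \cite{Xu2} removed the ambiguity in the hyperbolic case.

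In higher dimensions there are finite families with the same finite quotients. They come from Galois conjugate varieties and from arithmetic lattices (cf.\ \cite{BCG}, \cite{Sto}, and for the K\"ahler property \cite{DHZ}). Some invariants which survive are studied in \cite{HuNg}. We show that finiteness itself fails as soon as it can.

\begin{theorem}\label{infinite}
Let $F$ be a closed oriented surface of genus at least $4$. There are a closed oriented surface $B$ and $F$-bundles $E_0,E_1,E_2,\dots$ over $B$ whose fundamental groups are pairwise non-isomorphic and all have the same finite quotients. They can be chosen so that $E_0$ is a smooth complex projective surface and no other $E_i$ is homotopy equivalent to a compact complex surface.
\end{theorem}

These are closed aspherical 4-manifolds. Their groups embed in $\Aut(\pi_1(F))\times\pi_1(B)$, so they are residually finite. The groups have trivial center, so products with a torus give infinite families in each dimension above four.

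Theorem \ref{infinite} comes from a classification. Let $F$ and $B$ be closed oriented surfaces of genera $g,h\ge2$. A monodromy homomorphism $\rho:\pi_1(B)\to\Mod(F)$ to the mapping class group determines an oriented bundle
$$F\to E_\rho\to B.$$
Let $G_\rho$ be the closure of the image of $\rho$ in the profinite group $\Out(\hpi(F))$. For a profinite group $G$ put $H_2(G)=\varprojlim H_2(G/U;\bZ)$, with $U$ open and normal. Let $C_\rho\subset H_2(G_\rho)$ be the closed subgroup generated by $\rho_*[B]$. An isomorphism of completed bundle groups is {\em fiber preserving} if it matches the closures of the fiber subgroups.

\begin{theorem}\label{criterion}
There is a fiber preserving isomorphism $\hpi(E_\rho)\cong\hpi(E_{\rho'})$ if and only if the pairs $(G_\rho,C_\rho)$ and $(G_{\rho'},C_{\rho'})$ are conjugate in $\Out(\hpi(F))$.
\end{theorem}

Hempel's theorem may be read as saying that over a circle a finite monodromy group matters but the choice of its generator does not. Theorem \ref{criterion} says that over a surface just one homology class has to be added, whatever the monodromy group. Call $\rho$ {\em dense} if $G_\rho$ is the closure of all of $\Mod(F)$.

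\begin{theorem}\label{dense}
Consider bundles with dense monodromy, fiber genus at least $4$ and base genus at least $2$. Two of them have fundamental groups with the same finite quotients if and only if they have the same fiber genus, the same base genus, and the same signature up to sign.
\end{theorem}

Our second class of examples concerns groups with distinguished subgroups, as do the peripheral pairs of \cite{Hem}. A {\em system} $\sS=(S;N_1,\dots,N_r)$ is a group with $r$ normal subgroups. Its {\em finite quotients} are the systems
$$\sS/U=(S/U;\,N_1U/U,\dots,N_rU/U)$$
with $U$ normal of finite index, taken up to isomorphism.

Let $X$ be a closed, connected, oriented smooth manifold of dimension $n=3$ or $4$, and put $r=n-1$. A {\em splitting} of $X$ is a Heegaard splitting if $n=3$ and a trisection \cite{GaKi} if $n=4$. In either case there are $r$ handlebodies $H_i$ with a common boundary surface $\Sigma$, whose genus we assume positive. For $n=4$ they cut $X$ into three {\em sectors}, each a copy of $\natural^k(S^1\times B^3)$ bounded by two of the $H_i$. The system of the splitting is
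$$\sX=(\pi_1(\Sigma);K_1,\dots,K_r),\qquad K_i=\ker(\pi_1(\Sigma)\to\pi_1(H_i)).$$
It determines $X$ up to diffeomorphism. For $n=4$ this is a theorem of Abrams, Gay and Kirby \cite{AGK}, and $\sX$ is their {\em group trisection}.

Call a connected space {\em $\pi$-finite} if its homotopy groups are finite and almost all zero. Following \cite{ArMa}, we say that $X$ and $X'$ have the same {\em profinite homotopy type} if there are bijections of based homotopy classes $[X,Y]\cong[X',Y]$, natural in the $\pi$-finite space $Y$.

\begin{theorem}\label{split}
Let $X$ and $X'$ have the same dimension, $3$ or $4$. The systems of splittings of $X$ and $X'$ have the same finite quotients if and only if the splittings have the same genus and $X$ and $X'$ have the same profinite homotopy type.
\end{theorem}

No stabilization is needed. So although a group trisection determines the smooth structure, its finite quotients do not see it. This may be compared with the finitary Andrews--Curtis theorem \cite{BLM} and with Reutter's theorem on semisimple field theories \cite{Reu}.

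Section 2 contains the group theory, and Theorems \ref{criterion} and \ref{split} are proved in section 3. Theorem \ref{dense} is proved in section 4 and Theorem \ref{infinite} in section 5.

Both classifications start from a counting formula of Turaev \cite{Tur}. From it we deduce a form of Gasch\"utz's lemma \cite{Gas} for surface groups. The discrete counterpart of that result holds after adding handles \cite{Liv}, \cite{DuTh}. The idea of using the original lemma of Gasch\"utz to produce infinitely many extensions of a free group with one completion is, as far as we recall, due to P.~Piwek.

\section{Group results}
In the first two lemmas $B$ is a closed oriented surface of genus $h\ge1$ and
$$\pi=\pi_1(B)=\langle a_1,b_1,\dots,a_h,b_h:\ [a_1,b_1]\cdots[a_h,b_h]=1\rangle,\qquad [a,b]=aba^{-1}b^{-1}.$$
The first is Turaev's extension \cite{Tur} of the Frobenius--Mednykh formula. We include its short proof.

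\begin{lemma}\label{count}
Let $K$ be a normal subgroup of a finite group $G$. For an irreducible character $\chi$ of $K$ let $S_\chi\subset G/K$ be its stabilizer. There are homomorphisms $\omega_\chi:H_2(S_\chi)\to\bC^\times$ such that every homomorphism $\alpha:\pi\to G/K$ has exactly
$$|K|^{2h-1}\sum_{\chi:\ \alpha(\pi)\subset S_\chi}\chi(1)^{2-2h}\,\omega_\chi(\alpha_*[B])$$
lifts to $G$.
\end{lemma}

\begin{proof}
Let $x_i,y_i\in G$ lift $\alpha(a_i),\alpha(b_i)$. Put $T_i=\sum[a,b]\in\bC[G]$, summed over $a\in Kx_i$ and $b\in Ky_i$. Then $T=T_1\cdots T_h$ lies in $\bC[K]$. The number of lifts is its coefficient at $1$, which is $|K|^{-1}\sum_\chi\chi(1)\chi(T)$.

Each $T_i$ commutes with $K$. For $k\in K$ we have $\sum ka\otimes a^{-1}=\sum a\otimes a^{-1}k$, summed over any coset of $K$. Applying this to each of the two cosets gives
$$zT_i=T_i\,y_izy_i^{-1},\qquad T_iz=x_izx_i^{-1}\,T_i$$
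for $z$ central in $\bC[K]$. Taking for $z$ the idempotent of $\chi$, we see that $\chi(T)=0$ unless every $x_i$ and $y_i$ fixes $\chi$.

Let $R$ be the representation with character $\chi$, and $d=\chi(1)$. By Schur's lemma $R$ extends to a projective representation of the preimage of $S_\chi$, with $R(kx)=R(k)R(x)$ and $R(xk)=R(x)R(k)$ for $k\in K$. Its cocycle comes from $S_\chi$. So there is a character $\omega_\chi$ of $H_2(S_\chi)$ such that, if $\alpha(\pi)\subset S_\chi$,
$$R\Big(\prod[a'_i,b'_i]\Big)=\omega_\chi(\alpha_*[B])\prod[R(a'_i),R(b'_i)]$$
for all $a'_i\in Kx_i$, $b'_i\in Ky_i$. The orthogonality relations give
$$\sum_{a,b}[R(a),R(b)]=\frac{|K|}{d}\sum_b\tr R(b)\,R(b)^{-1}=\Big(\frac{|K|}{d}\Big)^2I.$$
Hence $\chi(T)=d\,(|K|/d)^{2h}\omega_\chi(\alpha_*[B])$.
\end{proof}

\begin{lemma}\label{gas}
Let $\alpha,\beta:\widehat\pi\to G$ be epimorphisms of profinite groups. There is $\theta\in\Aut(\widehat\pi)$ with $\alpha=\beta\theta$ if and only if $\alpha_*[B]$ and $\beta_*[B]$ generate the same closed subgroup of $H_2(G)$.
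\end{lemma}

\begin{proof}
Suppose they generate the same subgroup, and first let $G$ be finite. Then $\alpha_*[B]=u\beta_*[B]$ for an integer $u$ prime to $|H_2(G)|$. Let $G'\to G$ be an epimorphism of finite groups. Since $\alpha$ and $\beta$ are onto, the same characters $\chi$ occur for both in Lemma \ref{count}. So their numbers of lifts to $G'$ are Galois conjugate. Being integers, they are equal. The same holds for each subgroup of $G'$ which maps onto $G$. By induction on $|G'|$, the numbers of surjective lifts are equal.

Now let $G$ be arbitrary. For an open normal subgroup $U$ of $\widehat\pi$ apply this to the map $\widehat\pi/U\to G/\beta(U)$ induced by $\beta$. The reduction of $\beta$ has a surjective lift, namely the quotient map. Hence the reduction of $\alpha$ has one too. As $U$ varies these lifts form an inverse system of non-empty finite sets. A point of the limit is a surjective endomorphism $\theta$ of $\widehat\pi$ with $\beta\theta=\alpha$. Finitely generated profinite groups are Hopfian, so $\theta$ is an automorphism.

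For the converse we may assume $G$ finite. A homomorphism $H_2(G)\to\bQ/\bZ$ defines a central extension of $G$ by $\bQ/\bZ$. It kills $\alpha_*[B]$ exactly when $\alpha|\pi$ lifts to this extension. The extension is locally finite, so this happens exactly when $\alpha$ has a continuous lift with finite image. That property is unchanged by automorphisms of $\widehat\pi$. Thus $\alpha_*[B]$ and $\beta_*[B]$ have the same annihilator.
\end{proof}

We turn to systems. A {\em morphism} of systems is a homomorphism taking each distinguished subgroup into the corresponding one. It is an {\em epimorphism} if it is onto on the group and on each distinguished subgroup. The {\em completion} of $\sS$ is $\widehat S$ with the closures of the $N_i$.

\begin{lemma}\label{systems}
Two systems whose underlying groups are finitely generated have the same finite quotients if and only if their completions are isomorphic. This holds if they have the same number of morphisms to each finite system.
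\end{lemma}

\begin{proof}
Suppose $\sS$ and $\sS'$ have the same finite quotients. The epimorphisms $\sS\to\sS'/U$ form an inverse system of non-empty finite sets, and so give an epimorphism of completions. There is one in the other direction as well, and the Hopf property makes both isomorphisms. The converse is clear. Finally, a morphism is an epimorphism onto its image system. So the numbers of morphisms to finite systems determine the numbers of epimorphisms, by induction.
\end{proof}

From here on $r$ is $2$ or $3$ and $n=r+1$. For a proper subset $I$ of $\{1,\dots,r\}$, possibly empty, put $S_I=S/\prod_{i\in I}N_i$. Let $P(\sS)$ be the homotopy colimit of the classifying spaces $BS_I$. Its homology is that of the total complex of their chain complexes, with $C_q(BS_I)$ in degree $q+r-1-|I|$. Projection to the term $I=\emptyset$ gives a natural map
$$\partial:H_n(P(\sS))\to H_2(S).$$
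If $S$ is finite then $H_n(P(\sS))$ is finite.

For a splitting of $X$ put $X_\emptyset=\Sigma$ and $X_{\{i\}}=H_i$. When $r=3$ let $X_{\{i,j\}}$ be the sector bounded by $H_i\cup H_j$. Each $X_I$ is aspherical, with group $\pi_1(\Sigma)/\prod_{i\in I}K_i$. Hence $P(\sX)\simeq X$, and we orient $\Sigma$ so that $\partial[X]=[\Sigma]$. A morphism $\rho:\sX\to\sS$ therefore has a class
$$[\rho]=\rho_*[X]\in H_n(P(\sS)),\qquad\partial[\rho]=\rho_*[\Sigma].$$
Choose standard generators $a_j,b_j$ of $\pi_1(\Sigma)$ such that the $a_j$ bound a complete system of disks in $H_r$.

\begin{lemma}\label{twist}
Suppose $N_1\cap\dots\cap N_r=1$. Put $N=N_r$ and $W=N_1\cap\dots\cap N_{r-1}$. There is a homomorphism from the coinvariants
$$\tau:(N^{ab}\otimes W^{ab})_S\to H_n(P(\sS))$$
with the following properties.

(i) Its image is the kernel of $H_n(P(\sS))\to H_n(P(\sS/W))$.

(ii) Let $\rho:\sX\to\sS$ be a morphism and $w\in W$. Replacing $\rho(b_j)$ by $\rho(b_j)w$, for one $j$, gives a morphism $\rho'$, and
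$$[\rho']=[\rho]\pm\tau(\rho(a_j)\otimes w)$$
with a sign independent of $w$.
\end{lemma}

\begin{proof}
Since $N\cap W=1$, the subgroups $N$ and $W$ commute, and $S$ is the fiber product of $S/W$ and $S/N$ over $Q=S/NW$. We use bar constructions. Then $BS$ is the fiber product of the fibrations $B(S/W)\to BQ$ and $B(S/N)\to BQ$, whose fibers are $BN$ and $BW$.

Let $R$ be the double mapping cylinder of $B(S/W)\leftarrow BS\to B(S/N)$. It maps to $BQ$ with homotopy fiber the join $BN*BW$. This join is 2-connected and has $H_3=N^{ab}\otimes W^{ab}$. By the Serre spectral sequence
$$H_4(BQ,R)\cong(N^{ab}\otimes W^{ab})_S.$$
Here $x\otimes w$ corresponds to the join of the loops $x$ and $w$. This 3-sphere consists of the torus in $BS$ spanned by $x$ and $w$, and the solid tori which that torus bounds in $B(S/W)$ and $B(S/N)$.

The diagrams of $\sS$ and $\sS/W$ differ only at $I=\emptyset$ and $I=\{r\}$. In the mapping cone of the map of total complexes, the remaining terms form an acyclic subcomplex. The quotient is the chain complex of $(BQ,R)$, shifted by $r-2$. So
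$$H_{n+1}(P(\sS/W),P(\sS))\cong H_4(BQ,R).$$
Let $\tau$ be the boundary map of the pair. This gives (i).

For (ii), $w$ commutes with $\rho(a_j)\in N$, so $\rho'$ respects the surface relation. It agrees with $\rho$ on every $a_i$, and also modulo $W$. So it is a morphism.

Represent $\rho$ by a commuting family of maps $X_I\to BS_I$. Let $D\times[0,1]\subset H_r$ be a collar of the disk bounded by $a_j$. After a homotopy, the collar goes to the base point of $B(S/N)$ and each $\partial D\times\{t\}$ runs around the loop $\rho(a_j)$ in $BN\subset BS$. Now alter both maps by letting the coordinate $t$ run around the loop $w$. For this we use $BW\subset B(S/N)$ and $BN\times BW\subset BS$.

The projections to $B(S/W)$ and $BQ$ do not change, so the other maps of the family can be kept. The new family represents $\rho'$. The two fundamental cycles differ by the torus spanned by $\rho(a_j)$ and $w$, together with the solid torus $D\times S^1$ in $B(S/N)$. By the description above, this cycle represents $\pm\tau(\rho(a_j)\otimes w)$.
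\end{proof}

\section{Proofs}
{\em Proof of Theorem \ref{criterion}.}
The group $\hpi(F)$ has trivial center, and consequently
$$1\to\hpi(F)\to\hpi(E_\rho)\to\hpi(B)\to1$$
is exact \cite{And}. An extension with centerless kernel is determined by its outer action. Thus $\hpi(E_\rho)$ is the pullback of $\Aut(\hpi(F))\to\Out(\hpi(F))$ along the continuous extension $\widehat\rho$ of $\rho$.

So a fiber preserving isomorphism exists if and only if $\phi\widehat\rho\phi^{-1}=\widehat\rho\,'\theta$ for some $\phi\in\Out(\hpi(F))$ and $\theta\in\Aut(\hpi(B))$. By Lemma \ref{gas}, a given $\phi$ admits such a $\theta$ if and only if it conjugates $(G_\rho,C_\rho)$ to $(G_{\rho'},C_{\rho'})$. \qed

\medskip
Recall that a group is {\em good} if it has the same cohomology as its completion for all finite coefficient modules. Free groups, surface groups and iterated extensions of surface groups are good \cite[I.2.6]{Ser}.

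\medskip
{\em Proof of Theorem \ref{split}.}
Suppose first that $\sX$ and $\sX'$ have the same finite quotients. By Lemma \ref{systems} their completions are isomorphic, so the genera agree. The completion of $\sX$ determines the inverse system of spaces $P(\sX/U)$.

By van Kampen's theorem, the map from $X\simeq P(\sX)$ to this inverse system induces an isomorphism of profinite fundamental groups. Each $\pi_1(X_I)$ is good. So by Mayer--Vietoris the map also induces an isomorphism on cohomology with finite local coefficients. By \cite[Theorem 4.3]{ArMa} these two properties imply that $[X,Y]=\varinjlim[P(\sX/U),Y]$ for $\pi$-finite $Y$. Hence $X$ and $X'$ have the same profinite homotopy type.

Conversely, suppose both splittings have genus $h$, and let $f\mapsto f'$ be natural bijections $[X,Y]\to[X',Y]$. Taking $Y=K(\bZ/m,q)$ gives compatible isomorphisms $H^q(X;\bZ/m)\cong H^q(X';\bZ/m)$. In degree $n$ they are given by a unit $u\in\widehat\bZ$, and naturality gives
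\begin{equation}\label{unit}
f'_*[X']=u\,f_*[X]
\end{equation}
in the finite group $H_n(Y)$. The Euler characteristics also agree. For a trisection $\chi(X)=2+h-3k$, so the sectors of $X$ and $X'$ have the same rank $k$. Let $\gamma$ be the automorphism of the maximal cyclotomic field which raises roots of unity to the power $u$.

For a finite system $\sS$ with $\bigcap N_i=1$ and a character $c:H_n(P(\sS))\to\bC^\times$, put
$$Z(\sX;\sS,c)=\sum_{\rho:\sX\to\sS}c([\rho]).$$
We claim that
\begin{equation}\label{claim}
Z(\sX';\sS,c)=\gamma\big(Z(\sX;\sS,c)\big).
\end{equation}
The proof is by induction on $|S|+\sum|N_i|$.

{\em Case 1: some $r-1$ of the $N_i$ have non-trivial intersection.} Renumbering in all the systems, we may assume $W\ne1$ in the notation of Lemma \ref{twist}. Put
$$N_0=\{x\in N:\ c\tau(x\otimes w)=1\text{ for all }w\in W\}.$$
This is a normal subgroup of $S$.

Consider the morphisms $\rho$ for which $j$ is the least index with $\rho(a_j)\notin N_0$. The group $W$ acts freely on them by changing $\rho(b_j)$. By Lemma \ref{twist}(ii), the sum of $c([\rho])$ over an orbit is a multiple of the sum of a non-trivial character of $W$. So it is zero. The remaining morphisms are those to the system $\sS_0$ obtained by replacing $N_r$ with $N_0$. Therefore
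$$Z(\sX;\sS,c)=Z(\sX;\sS_0,c_0),$$
where $c_0$ is the pullback of $c$. The same holds for $\sX'$. If $N_0\ne N$, induction applies.

If $N_0=N$, then by Lemma \ref{twist}(i) $c$ is the pullback of a character $\bar c$ of $H_n(P(\sS/W))$. Recall that $S$ is the fiber product of $S/W$ and $S/N$. So the lifts of a morphism $\sX\to\sS/W$ to a morphism $\sX\to\sS$ correspond to the lifts of $\pi_1(H_r)\to S/NW$ to $S/N$. The conditions on $K_1,\dots,K_{r-1}$ are automatic, since $W\subset N_i$ for $i<r$. As $\pi_1(H_r)$ is free of rank $h$,
$$Z(\sX;\sS,c)=|W|^h\,Z(\sX;\sS/W,\bar c),$$
and likewise for $\sX'$. The distinguished subgroups of $\sS/W$ have trivial intersection, so induction applies again.

{\em Case 2: every $r-1$ of the $N_i$ have trivial intersection.} If $r=2$, both $N_i$ are trivial and $P(\sS)\simeq BS$. The morphisms $\sX\to\sS$ are then the elements of $[X,BS]$, and \eqref{claim} follows from \eqref{unit}.

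Let $r=3$. The $N_i$ commute with one another. So for every $I\subset\{1,2,3\}$ the multiplication map $\prod_{i\in I}N_i\to S$, defined on the direct product, is a crossed module. Let $Y_I$ be its classifying space. The groups $\pi_1(Y_I)$ and $\pi_2(Y_I)$ are the cokernel and kernel of this map, and the higher homotopy groups vanish. For proper $I$ the map is injective, so $Y_I\simeq BS_I$ compatibly. The space $Y=Y_{\{1,2,3\}}$ is $\pi$-finite. Put $A=\pi_2(Y)$.

The homotopy fiber of $Y_I\to Y$ is $\prod_{i\notin I}BN_i$, and the maps between these fibers are the projections. Write $\hat\imath$ for the complement of $\{i\}$. We draw two conclusions.

(a) $Y_I$ is the homotopy fiber product over $Y$ of the $Y_{\hat\imath}$ with $i\notin I$.

(b) The homotopy fiber of $P(\sS)\to Y$ is $BN_1*BN_2*BN_3$, which is 4-connected. So $H_4(P(\sS))=H_4(Y)$, and we regard $c$ as a character of $H_4(Y)$.

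Let $\mathcal M$ be the space of based, homotopy coherent maps of diagrams $(X_I)\to(Y_I)$, with $I$ proper. These $Y_I$ are aspherical. So the components of $\mathcal M$ are contractible and correspond to the morphisms $\sX\to\sS$.

Now $X$ is the union of the sectors $X_{\hat\imath}$, and $X_I=\bigcap_{i\notin I}X_{\hat\imath}$. By (a), a map of diagrams amounts to a based map $f:X\to Y$ together with a based lift of $f|X_{\hat\imath}$ to $Y_{\hat\imath}$ for each $i$. A sector has the homotopy type of a wedge of $k$ circles, and the fiber of $Y_{\hat\imath}\to Y$ is $BN_i$. So the space of its lifts has $|N_i|^k$ components, all contractible.

It follows that $\mathcal M\to\mathrm{Map}_*(X,Y)$ is, up to homotopy, a covering of degree $\prod|N_i|^k$. The fundamental group of $\mathrm{Map}_*(X,Y)$ at $f$ is $H^1(X,*;A)$, with coefficients twisted by $f$. Its order $e(f)$ is the number of lifts of $f_*:\pi_1(X)\to\pi_1(Y)$ to $A\rtimes\pi_1(Y)$. Hence exactly $\prod|N_i|^k/e(f)$ morphisms lie over the class of $f$, and
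$$Z(\sX;\sS,c)=\prod_i|N_i|^k\sum_{f\in[X,Y]}\frac{c(f_*[X])}{e(f)}.$$
(This is a Dijkgraaf--Witten sum for a 2-type, of the kind introduced in \cite{Yet}.) By naturality $e(f')=e(f)$. So \eqref{unit} gives \eqref{claim}.

To finish, let $\sG=(G;M_1,\dots,M_r)$ be any finite system, and put $K=\bigcap M_i$. Every lift to $G$ of a morphism $\sX\to\sG/K$ is a morphism to $\sG$. For an irreducible character $\chi$ of $K$ let $\sS_\chi$ be the system formed by $S_\chi$ and its intersections with the $M_i/K$. By Lemma \ref{count} the number of morphisms $\sX\to\sG$ is
$$|K|^{2h-1}\sum_\chi\chi(1)^{2-2h}\,Z(\sX;\sS_\chi,\omega_\chi\partial).$$
By \eqref{claim} the number for $\sX'$ is the image of this integer under $\gamma$, so the two are equal. Lemma \ref{systems} completes the proof. \qed

\section{Surface bundles vs their completions}
We now show that the completion often finds the fiber, and that it then knows the signature $\sigma$ up to sign. Throughout, $F\to E\to B$ and $F'\to E'\to B'$ are oriented bundles whose fibers and bases are closed surfaces of genus at least $2$.

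\begin{lemma}\label{fiber}
If $b_1(E)=b_1(B)$ and $b_1(E')=b_1(B')$, then every isomorphism $\hpi(E)\to\hpi(E')$ is fiber preserving. So is every isomorphism $\pi_1(E)\to\pi_1(E')$.
\end{lemma}

\begin{proof}
Let $A$ be the image of $\hpi(F)$ in $\hpi(B')$. It is a closed normal subgroup with some finite number $d$ of generators. By symmetry it is enough to show that $A=1$.

The hypothesis says that $\pi_1(F)$ has finite image in $H_1(E)$. So $A$ has finite image in the abelianization of $\hpi(B')$, and therefore has infinite index.

Suppose $A\ne1$. Choose an open normal subgroup $U$ with $m=[UA:U]\ge2$. There are open subgroups $V$ of arbitrarily large index with $A\subset V\subset UA$. For these $V=(V\cap U)A$. So $[V:V\cap U]=m$ and $(V\cap U)/(A\cap U)\cong V/A$. Fix a prime $p$ and let $b_1$ denote the $\bZ_p$-rank of the abelianization. Since $A\cap U$ has at most $md$ generators,
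$$m\,(b_1(V)-2)+2=b_1(V\cap U)\le b_1(V)+md.$$
This is false when the index of $V$ is large.

The last assertion follows because $\pi_1(F)=\pi_1(E)\cap\hpi(F)$.
\end{proof}

\begin{lemma}\label{sign}
If there is a fiber preserving isomorphism $\hpi(E)\cong\hpi(E')$, then $\sigma(E)=\pm\sigma(E')$.
\end{lemma}

\begin{proof}
Let $M=E\times_BE$, a closed aspherical 6-manifold, and let $\Delta:E\to M$ be the diagonal. The group $\hpi(M)$ is an extension of $\hpi(B)$ by $\hpi(F)\times\hpi(F)$, as in section 3. So it is the fiber product of two copies of $\hpi(E)$ over $\hpi(B)$. The given isomorphism thus induces $\hpi(M)\cong\hpi(M')$, compatibly with the diagonals.

Fix $m\ge1$. By goodness we obtain ring isomorphisms
$$H^*(E;\bZ/m)\cong H^*(E';\bZ/m),\qquad H^*(M;\bZ/m)\cong H^*(M';\bZ/m)$$
which commute with $\Delta^*$. They respect evaluation on the fundamental classes up to units of $\bZ/m$.

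The Poincar\'e dual $\delta\in H^2(M;\bZ/m)$ of the diagonal is characterized by
$$\langle\delta\cup x,[M]\rangle=\langle\Delta^*x,[E]\rangle\quad\text{for all }x\in H^4(M;\bZ/m).$$
So $\delta$ is preserved up to a unit. Hence so is $e=\Delta^*\delta$, the Euler class of the tangent bundle along the fibers. The signature theorem gives $3\sigma(E)=\langle e^2,[E]\rangle$. Thus $3\sigma(E)$ and $3\sigma(E')$ generate the same ideal of $\bZ/m$ for every $m$, and so agree up to sign.
\end{proof}

{\em Proof of Theorem \ref{dense}.}
A dense monodromy group maps onto $\Sp(2g,\bZ/p)$ for every prime $p$. So its coinvariants on $H_1(F)$ vanish, and $b_1(E)=b_1(B)$. By Lemma \ref{fiber} any isomorphism of completions is fiber preserving. The genera then agree, and Lemma \ref{sign} applies.

Conversely, let $\rho,\rho':\pi_1(B)\to\Mod(F)$ be dense with $\sigma(E_\rho)=\pm\sigma(E_{\rho'})$. Composing $\rho'$ with an orientation reversing automorphism if necessary, we make the signatures equal. For $g\ge4$ we have $H_2(\Mod(F))\cong\bZ$ (Harer; see \cite{KoSt}), and the signature is a non-zero homomorphism on this group \cite{Mey}. So $\rho_*[B]=\rho'_*[B]$. Hence $(G_\rho,C_\rho)=(G_{\rho'},C_{\rho'})$, and Theorem \ref{criterion} applies. \qed

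\section{Examples}
Fix $F$ of genus $g\ge4$. For Theorem \ref{infinite} we need infinitely many dense monodromy groups which have a bounded number of generators and carry a fixed non-zero signature. We find them first in $\Sp(2g,\bZ)$. Dense free subgroups of arithmetic groups, obtained by ping-pong, go back to \cite{Hum} and \cite{SoVe}.

The signature will be supplied by a Fuchsian group. Let $\mathcal D$ be an indefinite quaternion division algebra over $\bQ$, and let $\iota$ be a pure quaternion with $\iota^2<0$. Left multiplication by elements of norm one preserves the symplectic form $\tr(x\iota\bar y)$. Identify $\mathcal D$ with a symplectic summand $\bQ^4$ of $\bQ^{2g}$, and let these elements act trivially on its complement.

A torsion free subgroup $\Lambda$ of finite index in the norm one units of an order then lies in $\Sp(2g,\bZ)$. It is a cocompact lattice in $\mathrm{SL}(2,\bR)$, so it has no non-trivial unipotent elements. As a real symplectic representation, $\bR^4=\bR^2\otimes\bR^2$ is the sum of two equally oriented copies of the standard one. The standard one has non-zero Euler number. So the first Chern class of the flat symplectic bundle is non-zero on $H_2(\Lambda;\bQ)$. These properties pass to subgroups of finite index.

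\begin{lemma}\label{ping}
After $\Lambda$ is replaced by a subgroup of finite index, there are subgroups $\Phi_m$ with $\Lambda\subset\Phi_m\subset\Sp(2g,\bZ)$, for all large $m$, such that:

(i) their numbers of generators are bounded;

(ii) each is dense in $\Sp(2g,\widehat\bZ)$;

(iii) no two are conjugate in $\GL(2g,\bZ)$.
\end{lemma}

\begin{proof}
The symplectic form induces a symmetric form $\langle\ ,\ \rangle$ on $V=\bigwedge^2\bR^{2g}$. An isotropic plane gives a null line in $V$. Call two planes {\em transverse} if their lines are not orthogonal.

Let $L$ be the circle of isotropic planes $\ell\otimes\bR^2\subset\bR^4$, where $\ell$ is a line. As $\lambda\in\Lambda$ goes to infinity, the operators $\lambda/\|\lambda\|$ on $V$ accumulate only on rank one operators. By the Cartan decomposition in $\mathrm{SL}(2,\bR)$ these have the form $x\mapsto\langle x,\xi\rangle\eta$, where $\xi$ and $\eta$ represent points of $L$.

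The set $\Omega$ of isotropic planes transverse to every point of $L$ is open. It is not empty. Indeed, take a plane in $\bR^2\otimes\bR^2$ containing no tensor of rank one. It is complementary in $\bR^4$ to each Lagrangian $\ell\otimes\bR^2$. Adding suitable vectors from $(\bR^4)^\perp$ to a basis makes it isotropic without changing its pairing with $\bR^4$.

Let $t=T_vT_w$ be the product of the transvections along two orthogonal members $v,w$ of a symplectic basis, and put $\xi_t=v\wedge w$. On $V$,
\begin{equation}\label{unip}
t^kx=k^2\langle x,\xi_t\rangle\xi_t+O(k)\qquad(|k|\to\infty).
\end{equation}
The planes of the conjugates of $t$ are all the rational isotropic planes. So they are dense among isotropic planes.

The conjugates of $t$ generate $\Sp(2g,\bZ)$. For if $v,v',w$ are a basis of an isotropic summand, then $T_v=T_w^{-1}=T_{v'}$ modulo the normal closure of $t$. Any two primitive vectors are joined by a chain of such pairs $v,v'$. So the quotient is cyclic, and it is trivial because $\Sp(2g,\bZ)$ is perfect. Fix conjugates $t_1,\dots,t_s$ which generate.

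Choose two more conjugates $z,z'$ whose planes lie in $\Omega$, are transverse to each other, and are transverse to the planes of all the $t_i$. For large $k$ put
$$\mathcal U=\{z\}\cup\{z^{ik}t_iz^{-ik}:1\le i\le s\},$$
and define $\mathcal U'$ in the same way from $z'$. Each set generates $\Sp(2g,\bZ)$. By \eqref{unip} the planes of the elements of $\mathcal U$ are pairwise transverse and close to that of $z$. The same holds for $\mathcal U'$ and $z'$. So all the planes of $\mathcal U\cup\mathcal U'$ are pairwise transverse and lie in $\Omega$. Put
$$\Phi_m=\langle\,\Lambda,\ x^m\ (x\in\mathcal U),\ y^{m+1}\ (y\in\mathcal U')\,\rangle.$$
Then (i) is clear.

Let $p$ be a prime not dividing $m$, and let $x\in\mathcal U$. The closure of $\langle x^m\rangle$ consists of the matrices $1+a(x-1)$ with $a\in m\widehat\bZ$. So it contains the element which equals $x$ at $p$ and $1$ at all other primes. Hence the closure of $\Phi_m$ contains the factor $\Sp(2g,\bZ_p)$. If $p$ divides $m$, use $\mathcal U'$ instead. This proves (ii).

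Call $\Lambda$ and the groups $\langle x\rangle$, $x\in\mathcal U\cup\mathcal U'$, the {\em factors}. Give them thin disjoint cones in $V-\{0\}$, about the lines of $L$ and the line of $\xi_x$ respectively. By transversality, all but finitely many elements of a factor map the other cones into its own cone, and at least double the lengths of their vectors. Pass to a subgroup of finite index in $\Lambda$ which avoids its non-trivial exceptions. Take $m$ large enough to avoid those of the other factors.

A cyclically reduced word with at least two syllables in the generating subgroups of $\Phi_m$ now maps some cone into itself and expands it. So it is not unipotent. Therefore each unipotent element of $\Phi_m$ is conjugate to a power of some $x^m$ or $y^{m+1}$, and is congruent to $1$ modulo $m$ or modulo $m+1$. For $m'<m$ the element $z^{m'}\in\Phi_{m'}$ satisfies neither congruence. This proves (iii).
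\end{proof}

\begin{prop}\label{many}
There is an integer $\sigma_1>0$, depending on $g$, with the following property. If $\sigma$ is a multiple of $\sigma_1$, possibly zero, and $h$ is large in terms of $g$ and $\sigma$, then there are infinitely many $F$-bundles over the surface of genus $h$ with dense monodromy, signature $\sigma$, and pairwise non-isomorphic fundamental groups.
\end{prop}

\begin{proof}
Let $\mathcal I$ be the kernel of the epimorphism $\Mod(F)\to\Sp(2g,\bZ)$. Johnson \cite{Joh} showed that $\mathcal I$ is finitely generated, and that $H_1(\mathcal I;\bQ)\cong\bigwedge^3H/H$ where $H=H_1(F;\bQ)$. Let $\widetilde\Lambda\subset\Gamma_m$ be the preimages of $\Lambda\subset\Phi_m$ in $\Mod(F)$.

Each $\Gamma_m$ has at most $d$ generators, with $d$ independent of $m$. Every subgroup of finite index in $\Sp(2g,\bZ)$ is a congruence subgroup \cite{BMS}. So by Lemma \ref{ping}(ii) no proper subgroup of finite index in $\Mod(F)$ contains $\Gamma_m$.

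The central element $-1$ acts as $-1$ on $H_1(\mathcal I;\bQ)$. Hence $H^2(\Sp(2g,\bZ);H_1(\mathcal I;\bQ))=0$. In the exact sequence
$$H_2(\widetilde\Lambda;\bQ)\to H_2(\Lambda;\bQ)\to H_1(\mathcal I;\bQ)_\Lambda$$
the second map is cap product with the restriction of a class in this group. So the first map is onto.

The signature of a bundle is $\pm4$ times the first Chern number of its flat symplectic bundle \cite{Mey}. Hence some map of a closed surface group to $\widetilde\Lambda$ defines a bundle of signature $\sigma_1>0$. Taking connected sums of copies of this surface, suitably oriented, we get $\pi_1(B_0)\to\widetilde\Lambda$ with signature $\sigma$.

Let $B=B_0\#B_1$, where $B_1$ has genus at least $d$. Collapse $B$ to $B_0\vee B_1$. Use the map just found on $\pi_1(B_0)$, and map $\pi_1(B_1)$ onto $\Gamma_m$ through a free group. The resulting monodromy has image $\Gamma_m$, so it is dense. Its signature is $\sigma$, since a free group has no second homology.

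By Lemma \ref{fiber}, an isomorphism between two of these bundle groups preserves the fiber subgroup. It therefore conjugates the images of the actions on $H_1(F)$. By Lemma \ref{ping}(iii) the values of $m$ agree.
\end{proof}

{\em Proof of Theorem \ref{infinite}.}
The first assertion follows from Proposition \ref{many} and Theorem \ref{dense}.

For the second we use the standard complete curves in moduli space. Let $\mathcal M^\circ_g$ be the locus of smooth curves without non-trivial automorphisms. It carries a universal curve, whose monodromy is onto $\Mod(F)$. For $g\ge4$ its complement in the projective Satake compactification has codimension at least two. So a general one-dimensional linear section is a smooth complete curve in $\mathcal M^\circ_g$. Its fundamental group maps onto $\pi_1(\mathcal M^\circ_g)$ by the Lefschetz theorem \cite{GoMa}.

Pull the family back along a cyclic cover of this curve of degree $2\sigma_1$, totally ramified at many points. The result is a projective surface $E_0$. It has surjective monodromy and a fixed signature divisible by $\sigma_1$, and its base genus is as large as we like. Proposition \ref{many} and Theorem \ref{dense} give infinitely many bundles, with distinct groups, which share its finite quotients.

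A compact complex surface homotopy equivalent to one of them has even first Betti number, so it is K\"ahler. It is aspherical, so it contains no rational curve. Its Euler characteristic is $4(g-1)(h-1)>0$. By the Enriques--Kodaira classification it is minimal of general type. Its Chern numbers take finitely many values, so by \cite{Gie} there are finitely many such surfaces up to diffeomorphism. Discard the corresponding bundles. \qed

\medskip
Finite monodromy, which is the closest analog of Hempel's examples, already shows that the completion does not detect sections. The relation between sections and profinite splittings, a topological analog of Grothendieck's section conjecture, is discussed in \cite{LLSS}.

\begin{prop}
Over every closed oriented surface $B$ of genus $h\ge2$ there is a surface bundle $E$ which has no continuous section, although $\hpi(E)\to\hpi(B)$ splits.
\end{prop}

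\begin{proof}
Let $\rho:\pi_1(B)\to G=H_1(B;\bZ/5)$ be the natural map, and take for $F$ the corresponding cover of $B$. The deck group $G$ acts on $F$, so $\rho$ defines a bundle $E_\rho=(\widetilde B\times F)/\pi_1(B)$. It has a section, given by the covering $\widetilde B\to F$.

Put $\rho'(a_i)=2\rho(a_i)$ and $\rho'(b_i)=\rho(b_i)$. In $H_2(G)=\bigwedge^2G$ we have $\rho'_*[B]=2\rho_*[B]\ne0$. By Theorem \ref{criterion} the completed sequences of $E_\rho$ and $E=E_{\rho'}$ are isomorphic, so both split.

A section of $E$ is a $\rho'$-equivariant map $\widetilde B\to F$. It descends to $f:B\to B$ with $\rho f_*=\rho'$. Then $\deg f\equiv2\pmod5$. But a self-map of $B$ has degree $0$ or $\pm1$.
\end{proof}

We close with two cases of Theorem \ref{split}.

\begin{cor}
Trisections of equal genus of homotopy equivalent closed oriented smooth 4-manifolds have the same finite quotients. In particular every trisection of a homotopy 4-sphere has the same finite quotients as the standard trisection of $S^4$ of that genus.
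\end{cor}

By \cite{AGK} the smooth Poincar\'e conjecture in dimension four is equivalent to the statement that all these group trisections are stably standard. The corollary says that their completions are standard, even without stabilization. So no counterexample can be certified by the set of its finite quotients.

\begin{cor}
Any two Heegaard splittings of equal genus of a closed oriented 3-manifold have the same finite quotients. Splittings of closed oriented hyperbolic 3-manifolds have the same finite quotients if and only if the genera agree and the manifolds are homeomorphic.
\end{cor}

\begin{proof}
The profinite homotopy type determines $\hpi$. Among hyperbolic 3-manifolds this determines the manifold, by \cite{Xu2} and Mostow rigidity. The rest is Theorem \ref{split}.
\end{proof}

\end{document}
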